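# Central Limit Theorem and Bootstrap Approximations for the Largest Eigenvalue in High Dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We extend the high-dimensional central limit theorem from the largest coordinate of a sum of independent vectors to the largest eigenvalue of a sum of independent symmetric $p\times p$ matrices. The dimension still enters only through its logarithm. Up to logarithms, the error is $n^{-1/4}$ for Gaussian critical values, which is optimal under four moments, and $n^{-1/3}$ for the empirical and third-order matching bootstraps. For bounded summands, the Gaussian bound also holds without any lower bound on variances, provided the critical value is separated from the mean.

## 1. Introduction

Consider independent random real symmetric $p\times p$ matrices $X_1,\dots,X_n$ with mean zero, and fix a symmetric matrix $A$. Writing $\lambda(\cdot)$ for the largest eigenvalue, we study the distribution of
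$$
T_n=\lambda\Big(A+\frac1{\sqrt n}\sum_{i=1}^nX_i\Big)
$$
when $p$ may far exceed $n$. For diagonal matrices, $T_n$ is the max statistic, and its sublevel sets are rectangles. For general matrices they are spectrahedra.

In the diagonal case, Chernozhukov, Chetverikov, Kato and Koike [5] proved that Gaussian and bootstrap critical values satisfy
$$
|\mathrm P(T_n>c_{1-\alpha})-\alpha|\le C\Big(\frac{\log^5(pn)}n\Big)^{1/4}.\tag{1.1}
$$
Gao and Zhang [8] raised the exponent in the Gaussian approximation to $1/3$, and Lopes and Masini [12] reached $1/2$ up to logarithms. For bounded vectors, the sharp rate $(\log^3p/n)^{1/2}$ is due to He and Cheng [10] and to the authors of [5], in [6].

These results rely on the finitely many facets of a rectangle. Discretizing the sphere reduces $T_n$ to a max statistic, but replaces $\log p$ by at least $p$. For general matrices, Brailovskaya and van Handel [3] and Tropp [17] compare the location of the spectrum with that of a Gaussian model. Their error terms are at least as large as the Gaussian fluctuations, so they do not yield rejection probabilities. Arunachalam and Yao [1] obtained a distributional result, with a small exponent, for Rademacher series of positive semidefinite matrices. Results for sample covariance matrices require $p$ to be a small power of $n$ [9] or the eigenvalues to decay [11].

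We show that (1.1) holds for bounded matrices with no commutativity assumption. For the empirical and third-order matching bootstraps we obtain the stronger bound
$$
|\mathrm P(T_n>c_{1-\alpha})-\alpha|\le C\Big(\frac{\log^4(pn)\log n}n\Big)^{1/3}.\tag{1.2}
$$
We also treat sub-exponential matrices, remove the variance lower bound, and prove the Gaussian bound under four moments, where it is sharp. The gain over [6, 10] lies in the class of statistics. For bounded diagonal matrices their rate is better than ours, and we have not determined whether it extends to general matrices.

The main difficulty is that derivatives of a smoothed indicator are large on a thin strip around the boundary. We show that, on average over this strip, the Hessian of the trace exponential is close to a matrix of rank one. A nonlinear change of variables in Gaussian space, of the kind studied by Ramer [14], removes the rank-one part. The remainder is controlled by Stahl's theorem [15], whose use in Lindeberg's method we take from Tropp [17]. Our interpolation is a variant of the dropout path of Aronow and Lopatto, with the Gaussian seed of [6]; see [6, 10] for both. Comparing the bootstrap directly with the statistic through three moments follows Deng and Zhang [7].

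Section 2 states the results, Section 3 develops the comparison method, and Section 4 completes the proofs.

### 1.1. Notation

We assume $n\ge3$ and write $L=\log(pn)$. The operator and Euclidean norms are $\|\cdot\|$ and $|\cdot|$, a prime on a vector denotes transposition, and $\preceq$ is the semidefinite order. The derivative in a fixed direction $H$ is $\partial_H$. We write $\sigma_k(K)$ for the sum of the principal $k\times k$ minors of $K$, with $\sigma_0=1$. Probability and expectation given the data are $\mathrm P^*$ and $\mathrm E^*$.

## 2. Main Results

### 2.1. Gaussian and Bootstrap Critical Values

Let $G$ be a centered Gaussian symmetric matrix whose entries have the same covariances as those of $n^{-1/2}\sum_iX_i$. We denote by $c^G_{1-\alpha}$ the $(1-\alpha)$th quantile of $T_n^G=\lambda(A+G)$.

Let $c^B_{1-\alpha}$ be the conditional $(1-\alpha)$th quantile of $T_n^*=\lambda(A+n^{-1/2}\sum_iX_i^*)$. We allow the same resampling schemes as [5].

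- *Empirical bootstrap.* The $X_i^*$ are drawn with replacement from $X_1-\bar X_n,\dots,X_n-\bar X_n$.
- *Multiplier bootstrap.* Here $X_i^*=e_i(X_i-\bar X_n)$, with i.i.d. weights of mean zero and variance one, independent of the data. Each weight is the sum of a centered Gaussian variable, possibly zero, and an independent variable bounded by 3 in absolute value.

### 2.2. Regularity Conditions

Let $\mathbb S$ be the space of symmetric matrices that are block diagonal for a fixed partition of the $p$ coordinates, and suppose $A,X_i\in\mathbb S$. We write $H_j$ for the $j$th block of $H$, and $X_{ij}$ for that of $X_i$. A single block imposes no restriction, and blocks of size one give the max statistic. The blocks $(X_i,-X_i)$ give the operator norm.

Let $b_1>0$ and $b_2,B_n\ge1$.

**Condition B:** $\|X_i\|\le B_n$ almost surely for all $i$.

**Condition E:** $\mathrm E\exp(\|X_{ij}\|/B_n)\le2$ for all $i,j$.

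**Condition V:** $\|n^{-1}\sum_i\mathrm EX_i^2\|\le b_2^2$.

**Condition M:** $n^{-1}\sum_i\mathrm E(u'X_{ij}u)^2\ge b_1^2$ for every block $j$ and unit vector $u$.

**Condition S:** $X_i$ and $-X_i$ have the same law for all $i$.

For blocks of size one, Condition M is the variance lower bound of [5], and Condition V can be arranged by rescaling coordinates, which preserves rectangles. For large blocks Condition M is demanding. It holds, for example, if each block has an independent additive component $\zeta I$ with $\operatorname{Var}\zeta\ge b_1^2$. Theorem 2.3 dispenses with it.

Put $\bar B_n=B_n$ under Condition B and $\bar B_n=B_n\log n$ under Condition E. With $\delta=\bar B_n/\sqrt n$, define
$$
\epsilon_2=(\delta^2L^5)^{1/4},\qquad \epsilon_3=(\delta^2L^4\log n)^{1/3}.\tag{2.1}
$$
Note that $\epsilon_3\le\epsilon_2^{4/3}$.

### 2.3. Main Results

**Theorem 2.1 (Gaussian Approximation).** *Assume Conditions V and M, and either B or E. Then, for all $\alpha\in(0,1)$,*
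$$
|\mathrm P(T_n>c^G_{1-\alpha})-\alpha|\le C\Big(\frac{\bar B_n^2\log^5(pn)}n\Big)^{1/4},
$$
*where $C$ depends only on $b_1,b_2$. If Condition S also holds, the bound improves to $C\epsilon_3$.*

Since $A$ is arbitrary, this is a central limit theorem over all sets $\{H\in\mathbb S:H\preceq A\}$.

**Theorem 2.2 (Bootstrap Approximation).** *Assume Conditions V and M, and either B or E. For the empirical bootstrap, and for the multiplier bootstrap with $\mathrm Ee_i^3=1$,*
$$
|\mathrm P(T_n>c^B_{1-\alpha})-\alpha|\le C\Big(\frac{\bar B_n^2\log^4(pn)\log n}n\Big)^{1/3}.
$$
*For the other multiplier bootstraps the bound is $C\epsilon_2$. The constant depends only on $b_1,b_2$.*

The next result replaces Condition M by a single feature of the Gaussian statistic.

**Theorem 2.3 (Gaussian Approximation without a Variance Lower Bound).** *Assume Conditions B and V, and suppose*
$$
s=\min\{1,\;c^G_{1-\alpha}-\mathrm ET_n^G\}>0 .
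$$
*Then the conclusions of Theorem 2.1 hold with $C$ replaced by $C(\sqrt{\log n}/s)^{17}$, where $C$ depends only on $b_2$.*

We have not optimized the exponent 17.

### 2.4. Gaussian Approximation under a Fourth Moment Condition

**Theorem 2.4 (Four Moments).** *Assume Conditions V and M, and $n^{-1}\sum_i\mathrm E\|X_i\|^4\le B_n^2$. Then, with $C$ depending only on $b_1,b_2$,*
$$
|\mathrm P(T_n>c^G_{1-\alpha})-\alpha|\le C\Big(\frac{B_n^2\log^5(pn)}n\Big)^{1/4}.
$$

The exponent $1/4$ is optimal here: [6] gives diagonal examples with bounded $B_n$ and error of order $(\log^5p/n)^{1/4}$.

## 3. Main Theoretical Arguments

Dividing by $b_2$, we assume $\|\mathrm EG^2\|\le1$, and we put $b=b_1/b_2$. Write $G=M(\gamma)$, where $\gamma\sim N(0,I_d)$ and $M(y)=\sum_ky_kM_k$ with linearly independent $M_k\in\mathbb S$. By Cauchy–Schwarz and [16],
$$
\|M(y)\|\le|y|,\qquad \mathrm P(\|G\|>r)\le2pe^{-r^2/2}.\tag{3.1}
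$$
Constants are universal, except that they may depend on $b$ when Condition M is assumed.

### 3.1. Smoothing

Fix $\beta>0$. For $X\in\mathbb S$ define
$$
Z_j=\operatorname{tr}e^{\beta X_j},\quad Z=\sum_jZ_j,\quad \pi_j=Z_j/Z,\quad \rho_j=e^{\beta X_j}/Z_j,
$$
$$
\ell_j(H)=\operatorname{tr}\rho_jH_j,\qquad \Gamma_j[H]=\frac{\partial_H^2Z_j}{\beta^2Z_j},\qquad \Gamma=\sum_j\pi_j\Gamma_j .
$$
If $\rho_j$ has eigenvalues $r_k$ and orthonormal eigenvectors $u_k$, then
$$
\Gamma_j[H]=\sum_{k,l}\frac{r_k-r_l}{\log r_k-\log r_l}\,(u_k'H_ju_l)^2 .\tag{3.2}
$$
The coefficient, extended by continuity, lies between $\min(r_k,r_l)$ and $(r_k+r_l)/2$. Hence
$$
\ell_j(H)^2\le\Gamma_j[H]\le\operatorname{tr}\rho_jH_j^2\le\|H\|^2 .\tag{3.3}
$$
The derivative of $\ell_j$ is the bilinear form associated with $\beta(\Gamma_j-\ell_j^2)$, which is positive semidefinite. Therefore
$$
|\partial_K\ell_j(H)|\le\beta\sqrt{\Gamma_j[H]\Gamma_j[K]},\qquad |\partial_K\pi_j|\le\beta\pi_j\big(\sqrt{\Gamma_j[K]}+\sqrt{\Gamma[K]}\big).\tag{3.4}
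$$

**Lemma 3.1.** *Let $f=g(\log Z)$, where the derivatives of $g$ of orders $1,\dots,6$ are bounded by $K$ and vanish outside an interval $J$. Let $2\le r\le6$.*

*(i) We have $|\partial_H^rf|\le CK\beta^r\|H\|^{r-2}\Gamma[H]\,1\{\log Z\in J\}$.*

*(ii) Let $H_1,H_2,H_3\in\mathbb S$ have norm at most $\delta\le1/(4\beta)$. At any point $X+cH_1$ with $|c|\le4$, every derivative of $f$ of order $r$ in these directions has absolute value at most*
$$
CK\beta^r\delta^{r-2}\sum_{k=1}^3\Gamma[H_k]\;1\{\operatorname{dist}(\log Z,J)\le1\},
$$
*where $\Gamma$ and $Z$ are evaluated at $X$.*

*Proof.* Stahl's theorem [15] states that $Z(X+cH)/Z(X)=\int e^{\beta cz}\nu(dz)$ for a probability measure $\nu$ on $[-\|H\|,\|H\|]$. Its second moment is $\Gamma[H]$. A product of its moments of total degree $r$ is bounded by $\int|z|^rd\nu\le\|H\|^{r-2}\Gamma[H]$. The chain rule gives (i).

Polarization gives (ii) with $\Gamma$ and $Z$ evaluated at $X+cH_1$. Applied to $Z$ itself, it also shows that $F=\sum_k\partial^2_{H_k}Z$ satisfies $|\partial_{H_1}F|\le C\beta\delta F$. So $F$ changes by a bounded factor between $X$ and $X+cH_1$, while $\log Z$ changes by at most one. ∎

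Fix a smooth nonincreasing $g_0$ equal to one on $(-\infty,0]$ and zero on $[1,\infty)$. Set
$$
m=g_0(\log Z),\qquad \Phi_t(x)=\mathrm Em(x+\sqrt tG).
$$
Since $\beta\lambda\le\log Z\le\beta\lambda+\log p$,
$$
1\{\lambda\le-L/\beta\}\le m\le1\{\lambda\le L/\beta\}.\tag{3.5}
$$

### 3.2. Curvature and Anti-Concentration

Let $\mathsf \Gamma$ be the $d\times d$ matrix of the form $y\mapsto\Gamma[M(y)]$. Denote its largest eigenvalue by $\lambda_1$ and a corresponding unit eigenvector by $\mathsf n$. Define
$$
a_j=(\ell_j(M_k))_{k\le d},\qquad \mathsf B=\sum_j\pi_ja_ja_j',\qquad q=\operatorname{tr}\mathsf B,\qquad \omega=\operatorname{tr}\mathsf\Gamma-\lambda_1 .
$$
By (3.3),$$
\mathsf B\preceq\mathsf\Gamma,\qquad \operatorname{tr}\mathsf\Gamma\le1,\qquad |a_j|\le1 .
$$
The quantity $\omega$ measures how far $\mathsf\Gamma$ is from rank one. For $\tau\in(0,1]$, define the strip and its degenerate part by
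$$
\mathcal S=\{X:-1\le\log Z\le2\},\qquad \mathcal D=\{X\in\mathcal S:q<\tau^2,\ \omega<\tau^2\}.
$$

**Lemma 3.2.** *Under Condition M, the set $\mathcal D$ is empty for $\tau=b^2/6$.*

*Proof.* Fix a block $j$. With the notation of (3.2), let $z(u,v)=(u'M_{h,j}v)_{h\le d}$ and $z_{kl}=z(u_k,u_l)$. Let $\perp$ denote projection orthogonal to $\mathsf n$, and let $\omega_j$ be the trace of $y\mapsto\Gamma_j[M(y)]$ on $\mathsf n^\perp$. Then $\omega=\sum_j\pi_j\omega_j$. Put
$$
y_k=\mathsf n'z_{kk}\in[-1,1],\qquad D_{kl}=|z_{kk}^\perp|^2+|z_{ll}^\perp|^2+2|z_{kl}^\perp|^21\{k\ne l\}.
$$
By (3.2), $\sum_{k,l}r_kr_lD_{kl}\le2\omega_j$.

Every unit vector $u$ in the span of $u_k,u_l$ satisfies $|z(u,u)^\perp|^2\le D_{kl}$ and $|z(u,u)|\ge b$. If $D_{kl}\le b^2/2$, then $|\mathsf n'z(u,u)|\ge b/\sqrt2$ for all such $u$. By continuity the sign is constant, so $y_ky_l\ge b^2/2$. Otherwise we use $y_ky_l\ge-1$. In both cases,
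$$
y_ky_l\ge b^2/2-4D_{kl}/b^2 .
$$
Consequently $|a_j|^2\ge(\sum_kr_ky_k)^2\ge b^2/2-8\omega_j/b^2$. Averaging over $j$ gives $q\ge b^2/2-8\omega/b^2$. So $\omega<\tau^2$ forces $q\ge b^2/4\ge\tau^2$. ∎

For positive semidefinite $d\times d$ matrices, let
$$
Q_\Lambda(K)=\operatorname{tr}K\,\operatorname{tr}(\Lambda K)-\operatorname{tr}(\Lambda K^2),
$$
so that $Q_I=2\sigma_2$. At $(xx',yy')$, the associated bilinear form equals half of
$$
|x|^2y'\Lambda y+|y|^2x'\Lambda x-2(x'y)(x'\Lambda y)\ge0 .
$$
Thus $Q_\Lambda$ is nonnegative and increasing on the semidefinite cone.

**Lemma 3.3.** *Let $X=x+\sqrt tG$ with $x\in\mathbb S$ and $t>0$, and let $N=1+\|G\|$. For $0\le k\le5$,*
$$
\mathrm E\big[N^k1\{X\in\mathcal S\setminus\mathcal D\}\big]\le\frac{CL^{(k+1)/2}}{\tau^2\beta\sqrt t}.\tag{3.6}
$$
*If $\Lambda\succeq0$ and $\|\mathrm EM(\Lambda\gamma)^2\|\le1$, then*
$$
\mathrm E\big[Q_\Lambda(\mathsf\Gamma)1\{X\in\mathcal S\}\big]\le\frac{CL}{\beta^2t}.\tag{3.7}
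$$

*Proof.* Regard $U=\log(1+Z(X))/(\beta\sqrt t)$ as a function of $\gamma$, with gradient $w$ and Hessian $K$. Direct differentiation and (3.3) give
$$
|w'y|\le\|M(y)\|,\qquad K\succeq\beta\sqrt t\,\frac Z{(1+Z)^2}\,\mathsf\Gamma\succeq c\beta\sqrt t\,\mathsf\Gamma\,1\{X\in\mathcal S\}.\tag{3.8}
$$
Let $N_\Lambda=1+\|M(\Lambda\gamma)\|$. By (3.1), applied also to $M(\Lambda\,\cdot)$, we have $|w|,|\Lambda w|\le1$. Also, $N$ and $N_\Lambda$ are 1-Lipschitz and have $k$th moments at most $C_kL^{k/2}$. Gaussian integration by parts yields
$$
\mathrm E[N^k\operatorname{tr}K]=\mathrm E[N^k\gamma'w-kN^{k-1}w'\nabla N]\le CL^{(k+1)/2}.
$$
Since $\operatorname{tr}\mathsf\Gamma\ge\tau^2$ on $\mathcal S\setminus\mathcal D$, this proves (3.6).

The same calculation bounds $\mathrm E[N\operatorname{tr}(\Lambda K)]$ and $\mathrm E[N_\Lambda\operatorname{tr}K]$ by $CL$. Two integrations by parts give
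$$
\mathrm E\big[(\gamma'w-\operatorname{tr}K)(\gamma'\Lambda w-\operatorname{tr}(\Lambda K))\big]=\mathrm E\big[w'\Lambda w+\operatorname{tr}(\Lambda K^2)\big].
$$
Rearranging,
$$
\mathrm EQ_\Lambda(K)\le1+\mathrm E\big[N\operatorname{tr}(\Lambda K)+N_\Lambda\operatorname{tr}K+NN_\Lambda\big]\le CL .
$$
Now (3.7) follows from (3.8) and the monotonicity of $Q_\Lambda$. ∎

The event $|\lambda(X)-y|\le h$ is covered by $C(\beta h+L)$ events of the form $X-zI\in\mathcal S$, with $|z-y|\le h+L/\beta$. Under Condition M, we apply (3.6) to each and let $\beta\to\infty$. This gives an analog of Nazarov's inequality [13]:
$$
\mathrm P\big(|\lambda(x+\sqrt tG)-y|\le h\big)\le Ch\sqrt{L/t}.\tag{3.9}
$$

### 3.3. Removing the Rank-One Part

Lemma 3.1 and (3.6) bound summed derivatives of order $r$ by a multiple of $\delta^{r-2}\beta^{r-1}$. The following lemma, our key estimate, gains another factor $1/\beta$.

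**Lemma 3.4.** *Let $\mu$ be a finite measure on $\mathbb S$ with $\int H\otimes H\,d\mu=\mathrm E\,G\otimes G$, supported on $\|H\|\le\delta$. For $t\ge L/\beta^2$, $r\in\{3,4,5\}$ and $x\in\mathbb S$,*
$$
\int|\partial_H^r\Phi_t(x)|\,\mu(dH)\le C\tau^{-17}(\delta\beta)^{r-2}\Big(\frac Lt+\beta^2\,\mathrm P(x+\sqrt tG\in\mathcal D)^{1/2}\Big).
$$
*For $r=3$, the support condition may be replaced by $\int\|H\|^4d\mu\le\delta^2$.*

*Proof.* For $\mu$-almost every $H$ we can write $H=M(y)$, and $\int yy'd\mu=I$. Let $X=x+\sqrt tG$.

**Step 1: a vector field.** Take a smooth $\chi:\mathbb R\to[0,1]$ equal to one on $[0,1]$ and supported in $(-1,2)$. Let $\psi(q)=\{1-g_0(2q/\tau^2-1)\}/q$. It vanishes for $q\le\tau^2/2$ and equals $1/q$ for $q\ge\tau^2$. Define the following functions of $X$:
$$
P=\chi(\log Z)\psi(q)\mathsf B,\qquad v=Py,\qquad \widetilde H=M(y-v).
$$
Then $0\preceq P\preceq I$ and $|v|^2\le y'Py\le2\tau^{-2}\Gamma[H]$. It follows that
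$$
\|\widetilde H\|\le3\|H\|/\tau,\qquad \Gamma[\widetilde H]\le6\tau^{-2}\Gamma[H].\tag{3.10}
$$
For $z\in\mathbb R^d$,
$$
z'v=\chi(\log Z)\psi(q)\sum_j\pi_j\ell_j(H)\ell_j(M(z)).\tag{3.11}
$$
In particular, $|\gamma'v|\le2\tau^{-2}N\|H\|$.

Let $Dv$ be the matrix defined by $(Dv)z=\partial_{M(z)}v$. By (3.3) and (3.4), the sum in (3.11) is bounded by $\|H\|\sqrt{z'\mathsf\Gamma z}$. Its derivative in direction $K$ is bounded by $4\beta\|H\|\sqrt{z'\mathsf\Gamma z\,\Gamma[K]}$. Likewise,
$$
|\partial_K\log Z|\le\beta\sqrt{\Gamma[K]},\qquad |\partial_Kq|\le4\beta\sqrt{q\,\Gamma[K]}.
$$
Since $|\psi'(q)|\sqrt q\le C\tau^{-3}$, we obtain
$$
|z_1'(Dv)z_2|\le C\tau^{-3}\beta\|H\|\sqrt{z_1'\mathsf\Gamma z_1\;z_2'\mathsf\Gamma z_2}.\tag{3.12}
$$

**Step 2: the residual direction.** We claim that on $\{0\le\log Z\le1\}\setminus\mathcal D$,
$$
\Gamma[\widetilde H]\le C\tau^{-4}\,y'\big(\mathsf\Gamma\operatorname{tr}\mathsf\Gamma-\mathsf\Gamma^2\big)y .\tag{3.13}
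$$
Both sides are nonnegative quadratic forms in $y$, and the matrix on the right has $\mathsf n$ as an eigenvector. It therefore suffices to consider $y\perp\mathsf n$ and $y=\mathsf n$.

Suppose $y\perp\mathsf n$. Every eigenvalue of $\mathsf\Gamma$ on $\mathsf n^\perp$ is at most $\operatorname{tr}\mathsf\Gamma/2$, and $\operatorname{tr}\mathsf\Gamma\ge\tau^2$. So the form on the right is at least $\tau^2\Gamma[H]/2$, and (3.10) applies.

Suppose $y=\mathsf n$. The form on the right is then $\lambda_1\omega$. If $\omega\ge\tau^2$, we again use (3.10). Otherwise $q\ge\tau^2$ and $P=\mathsf B/q$. The trace of $\mathsf B$ on $\mathsf n^\perp$ is at most $\omega$, so
$$
\Gamma[\widetilde H]\le\lambda_1|(I-P)\mathsf n|^2\le\lambda_1(1-\mathsf n'P\mathsf n)\le\lambda_1\omega/\tau^2 .
$$

**Step 3: change of variables.** Since $Dv$ is bounded, the map $\gamma\mapsto\gamma-cv/\sqrt t$ is a diffeomorphism of $\mathbb R^d$ for small $|c|$. Substituting it into the Gaussian integral gives
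$$
\Phi_t(x+cH)=\mathrm E\Big[m(X+c\widetilde H)\det(I-cDv)\exp\Big(\frac{c\,\gamma'v}{\sqrt t}-\frac{c^2|v|^2}{2t}\Big)\Big].
$$
Differentiate $r$ times at $c=0$. Then $\partial^r_H\Phi_t(x)$ is a linear combination, with universal coefficients, of expectations of
$$
\Pi=\partial_{\widetilde H}^{k_0}m(X)\;\sigma_{k_1}(Dv)\;\Big(\frac{\gamma'v}{\sqrt t}\Big)^{k_2}\Big(\frac{|v|}{\sqrt t}\Big)^{2k_3},\qquad k_0+k_1+k_2+2k_3=r .
$$
Here $\widetilde H$ is held fixed when $m$ is differentiated. Each $\Pi$ vanishes outside $\mathcal S$.

**Step 4: integration.** Put $\kappa=N/(\beta\sqrt t)$. We show that
$$
\int|\Pi|\,d\mu\le C\tau^{-15}\delta^{r-2}\beta^r\kappa^{k_2+2k_3}1\{X\in\mathcal S\}.\tag{3.14}
$$
We also show that, if $k_2=k_3=0$ and $X\notin\mathcal D$, the right side may be multiplied by $Q_I(\mathsf\Gamma)$.

If $k_0\ge2$, Lemma 3.1(i) and Step 1 give
$$
|\Pi|\le C\tau^{-9}\beta^r\kappa^{k_2+2k_3}\|H\|^{r-2}\,\Gamma[\widetilde H]\,1\{0\le\log Z\le1\}.
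$$
Both assertions follow from (3.10) and (3.13).

Now let $k_0\le1$. Say that a seminorm $f$ has *size* $a$ if $f(H)\le a\|H\|$ and $\int f^2d\mu\le a^2$. By (3.1), the absolute value of a linear functional of norm $a$ has size $a$. Also, $|v|$ has size $C/\tau$. The integral of a product of $r$ seminorms is at most $\delta^{r-2}$ times the product of their sizes.

Expand $\sigma_{k_1}(Dv)$ in an eigenbasis of $\mathsf\Gamma$. By (3.12), it is a signed sum of products of $k_1$ linear functionals of $H$. The products of their sizes add up to at most $C(\tau^{-3}\beta)^{k_1}\sigma_{k_1}(\mathsf\Gamma)$. This proves (3.14) with the additional factor $\sigma_{k_1}(\mathsf\Gamma)\le1$. If $k_2=k_3=0$, then $k_1\ge2$, and this factor is at most $Q_I(\mathsf\Gamma)$.

It remains to take expectations. For $k\ge1$, (3.6) and $t\ge L/\beta^2$ give
$$
\mathrm E[\kappa^k1\{X\in\mathcal S\setminus\mathcal D\}]\le C\tau^{-2}L/(\beta^2t).
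$$
The terms with $k_2=k_3=0$ are bounded off $\mathcal D$ by (3.7). On $\mathcal D$ we use $\mathrm E[\kappa^k1\{X\in\mathcal D\}]\le C\mathrm P(X\in\mathcal D)^{1/2}$.

**Step 5: four moments.** Let $r=3$ and $\int\|H\|^4d\mu\le\delta^2$. By Cauchy–Schwarz, the bound for a product of three seminorms still holds, and hence so does (3.14). Only the use of (3.13) changes. It now gives
$$
\int\|H\|\,\Gamma[\widetilde H]\,d\mu\le C\tau^{-4}\delta\,Q_\Lambda(\mathsf\Gamma),\qquad \Lambda=\delta^{-1}\int\|H\|yy'\,d\mu .
$$
Cauchy–Schwarz also yields $\Lambda^2\preceq\delta^{-2}\int\|H\|^2yy'd\mu$. Therefore $\mathrm EM(\Lambda\gamma)^2\preceq\delta^{-2}\int\|H\|^2H^2d\mu\preceq I$, and (3.7) applies. ∎

### 3.4. A Comparison Theorem

Let $(\xi_i)_{i\in I_1\cup I_2}$ be independent centered elements of $\mathbb S$, where $I_1,I_2$ are disjoint finite sets of any size. Assume
$$
\|\xi_i\|\le\delta,\qquad \delta\ge n^{-1/2},\qquad \sum_{i\in I_k}\mathrm E\,\xi_i\otimes\xi_i=\mathrm E\,G\otimes G\quad(k=1,2).
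$$
Put $S_k=\sum_{i\in I_k}\xi_i$. With the notation (2.1), let $\epsilon=\epsilon_3$ if $\sum_{I_1}\mathrm E\xi_i^{\otimes3}=\sum_{I_2}\mathrm E\xi_i^{\otimes3}$, and $\epsilon=\epsilon_2$ otherwise.

**Theorem 3.1 (Comparison of Sums).** *Suppose $\operatorname{Var}(u'G_ju)\ge b^2$ for all blocks $j$ and unit vectors $u$. Then, for all $A\in\mathbb S$, $y\in\mathbb R$ and $h\ge0$,*
$$
|\mathrm P(\lambda(A+S_1)\le y)-\mathrm P(\lambda(A+S_2)\le y)|\le C\epsilon,\tag{3.15}
$$
$$
\mathrm P(|\lambda(A+S_1)-y|\le h)\le C(h\sqrt L+\epsilon_3).\tag{3.16}
$$

The constants do not depend on the number of summands. By the central limit theorem in fixed dimension, either family may therefore contain Gaussian summands that are limits of normalized sums of copies of bounded ones.

We may assume that $\epsilon$ is below a small constant. Set
$$
\beta=L^{3/2}/\epsilon,\qquad t_0=L/\beta^2 .
$$
In both cases $\delta L^2\le\epsilon^{3/2}$, so $\delta\beta\le1/4$ and $\beta^2\le n$. We will use the matrix Bernstein inequality [16] in the form
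$$
\mathrm P\Big(\Big\|\sum_i(\xi_i^2-\mathrm E\xi_i^2)\Big\|\vee\Big\|\sum_i(\xi_i^{\otimes2}-\mathrm E\xi_i^{\otimes2})\Big\|>r\Big)\le4p^2\exp\Big(-\frac{cr^2}{\delta^2(1+r)}\Big).\tag{3.17}
$$

For $u\in[0,1]$, put
$$
a=1+u(1-u),\qquad \varsigma=3u^2-2u^3,\qquad t=t_0+1-1/a .
$$
Let $\eta_i$ be independent Bernoulli variables with mean $\theta_i=(1-\varsigma)/a^3$ on $I_1$ and $\theta_i=\varsigma/a^3$ on $I_2$. With all ingredients independent, define
$$
W=a\sum_i\eta_i\xi_i,\qquad Y_u=W+\sqrt tG .
$$
In law, $Y_0=S_1+\sqrt{t_0}G$ and $Y_1=S_2+\sqrt{t_0}G$. The covariance of $Y_u$ does not depend on $u$. The next lemma needs no variance lower bound.

**Lemma 3.5.** *For all $x\in\mathbb S$ and $u\in[0,1]$,*
$$
|\mathrm Em(x+Y_u)-\mathrm Em(x+Y_{1/2})|\le C\tau^{-17}(\epsilon+n\Delta),\qquad \Delta=\sup_v\mathrm P(x+Y_v\in\mathcal D)^{1/2}.
$$

*Proof.* Let $\xi_i',\xi_i''$ be independent copies of $\xi_i$, and define
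$$
T_i(r,k)=\mathrm E\,\partial^r_{\xi_i'}\partial^k_{\xi_i''}\Phi_t(x+W-a\eta_i\xi_i),\qquad \bar T_i(r,k)=\mathrm E\,\partial^r_{\xi_i'}\partial^k_{\xi_i''}\Phi_t(x+W).
$$
Let $R_i$ be the expected supremum of the absolute sixth derivatives of $m$, in directions among $\xi_i,\xi_i',\xi_i''$, at the points $x+Y_u+c\xi_i$ with $|c|\le2$. By Lemma 3.1(ii) and (3.3),
$$
\sum_iR_i\le C\delta^4\beta^6\,\mathrm E\Big[\Big(1+\Big\|\sum_i\xi_i^2\Big\|\Big)1\{x+Y_u\in\mathcal S\}\Big]\le C\tau^{-2}\delta^4\beta^5\sqrt{L/t}+Cn\Delta .
$$
The last step uses (3.17), together with (3.6) conditionally on all $\xi_i,\eta_i$.

The heat equation and Taylor's formula give
$$
\frac d{du}\mathrm Em(x+Y_u)=\frac12\frac{dt}{du}\sum_{i\in I_1}\bar T_i(2,0)+\sum_i\Big\{\sum_{r=2}^5\frac{d(\theta_ia^r)}{du}\frac{T_i(r,0)}{r!}+O(R_i)\Big\}.\tag{3.18}
$$
Expanding in $a\eta_i\xi_i$, whose mean is zero, we also have
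$$
\begin{aligned}
\bar T_i(r,k)&=T_i(r,k)+O(R_i),&& r+k\in\{4,5\},\\
\bar T_i(r,0)&=T_i(r,0)+\theta_i\sum_{k=2}^{5-r}\frac{a^k}{k!}T_i(r,k)+O(R_i),&& r\in\{2,3\}.
\end{aligned}
$$
We use these relations to express (3.18) through the $\bar T_i$. The second-order terms cancel. The third-order terms equal
$$
u(1-u)\Big\{\sum_{I_2}\bar T_i(3,0)-\sum_{I_1}\bar T_i(3,0)\Big\}.
$$
This vanishes if the third moments agree. Otherwise we bound it using Lemma 3.4 and $u(1-u)\le2t$.

The terms of orders four and five have bounded coefficients. By polarization, they are controlled by pure derivatives in the directions $\xi_i'+c\xi_i''$ for $c=0,\dots,5$. Lemma 3.4 applies to the sum over $I_k$ of the laws of $(\xi_i'+c\xi_i'')/\sqrt{1+c^2}$, with $2\delta$ in place of $\delta$.

Since $\int_0^1t^{-1}du\le C\log(2/t_0)$ and $\int_0^1t^{-1/2}du\le C$, the total error is at most $C\tau^{-17}$ times
$$
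\delta\beta L+\delta^2\beta^2L\log(2/t_0)+\delta^4\beta^5\sqrt L+n\Delta ,
$$
where the first term is absent if the third moments agree.

If $\epsilon=\epsilon_2$, then $\delta\beta=\sqrt{t_0}$, and the first three terms are $\epsilon$, $\epsilon\sqrt{t_0}\log(2/t_0)$ and $\epsilon t_0$. If $\epsilon=\epsilon_3$, then $\delta^2\beta^3=\sqrt L/\log n$ and $t_0\ge1/n$, so the second and third terms are at most $C\epsilon$. ∎

*Proof of Theorem 3.1.* Choose $\tau$ as in Lemma 3.2, so that $\Delta=0$. By (3.1), $\sqrt{t_0}\|G\|\le2L/\beta$ with probability at least $1-1/n$. Put $h_0=6L/\beta$ and $F(y)=\mathrm P(\lambda(A+Y_{1/2})\le y)$. Then (3.5) and Lemma 3.5 give, for $k=1,2$,
$$
F(y-h_0)-C\tau^{-17}\epsilon\le\mathrm P(\lambda(A+S_k)\le y)\le F(y+h_0)+C\tau^{-17}\epsilon .\tag{3.19}
$$
At $u=1/2$ we have $t\ge1/5$, so $F$ is $C\sqrt L$-Lipschitz by (3.9). This proves (3.15). Taking the second family to be a copy of the first gives (3.16). ∎

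## 4. Proofs of Theorems 2.1–2.4

We keep the normalization of Section 3 and write $\xi_i=X_i/\sqrt n$. We may assume that each asserted bound is below a small constant. Condition E is treated at the end.

### 4.1. Proof of Theorem 2.1 under Condition B

Apply Theorem 3.1 with a second family consisting of $K$ independent copies of $(\xi_i/\sqrt K)_{i\le n}$, and let $K\to\infty$. Under Condition S, both third moments vanish. Finally, $T_n^G$ has no atoms by (3.9). ∎

### 4.2. Proof of Theorem 2.2 under Condition B

Let $\epsilon$ be the asserted rate. Let $e_i$ now denote Mammen's weights, which satisfy $|e_i|\le2$, $\mathrm Ee_i=0$ and $\mathrm Ee_i^2=\mathrm Ee_i^3=1$. Put $S^\circ=\sum_ie_i\xi_i$.

**Step 1: reduction to $S^\circ$.** Let $\mathcal E$ be the event that both norms in (3.17) are at most $b^2/4$. Since $\delta^{-2}\ge L^4/\epsilon_3^3$, we have $\mathrm P(\mathcal E^c)\le e^{-4L^2}$. On $\mathcal E$, Theorem 3.1 applies conditionally to $(e_i\xi_i)$, after rescaling by a constant.

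With probability at least $1-1/n$ we also have $\|\sum_i\xi_i\|\le C\sqrt L$. On these events, the centered matrices $\xi_i-\bar\xi$ satisfy the same variance bounds up to constants.

Every bootstrap scheme has the same total second moments as $(e_i(\xi_i-\bar\xi))$. The empirical and third-order matching schemes also have the same total third moments. Moreover, $\|\bar\xi\sum_ie_i\|\le CL/\sqrt n$ with conditional probability at least $1-1/n$. Hence (3.15) and (3.16) show that, with probability at least $1-C/n$,
$$
\sup_y|\mathrm P^*(T_n^*\le y)-\mathrm P^*(\lambda(A+S^\circ)\le y)|\le C\epsilon .\tag{4.1}
$$

**Step 2: the effect of deleting an observation.** Take $\beta=L^{3/2}/\epsilon_3$. Then $\delta^2\beta^3=\sqrt L/\log n$ and $\delta\beta\le1/\log n$. Fix $y$, and put
$$
x=A-yI,\qquad f=g_0(L^{-1}\log Z),\qquad \Psi=\mathrm E^*f(x+S^\circ).
$$
The function $f$ also satisfies (3.5). Define
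$$
\varphi_i(c)=\mathrm E^*f(x+S^\circ-e_i\xi_i+c\xi_i),\qquad D_i=\Psi-\varphi_i(0).
$$
Taylor expansions of $\mathrm E^*\varphi_i(e_i)$ and $\mathrm E^*e_i\varphi_i'(e_i)$, together with Lemma 3.1(ii), give
$$
D_i=\tfrac12\mathrm E^*[e_i\partial_{\xi_i}f(x+S^\circ)]+O\big(L^{-1}\beta^3\delta\,\mathrm E^*[1_{\mathcal T}\Gamma[\xi_i]]\big),
$$
where $\mathcal T=\{|\lambda(x+S^\circ)|\le2L/\beta\}$.

On $\mathcal E$, (3.16) gives $\mathrm P^*(\mathcal T)\le C\epsilon_3$, and (3.3) gives $\sum_i\Gamma[\xi_i]^2\le2\delta^2$. For a unit vector $(c_i)$, the matrix Hoeffding inequality [16] gives $\|\sum_ic_ie_i\xi_i\|\le C\delta\sqrt L$ with conditional probability at least $1-n^{-3}$. This norm never exceeds $2\delta\sqrt n$. Finally, $|\partial_Hf(x+S^\circ)|\le C\beta L^{-1}\|H\|1_{\mathcal T}$.

Bounding $\sum_ic_iD_i$ and maximizing over $(c_i)$, we obtain on $\mathcal E$
$$
|D|\le C\epsilon_3\Big(\frac{\beta\delta}{\sqrt L}+\frac{\beta^3\delta^2}L\Big)\le\frac{C\epsilon_3}{\log^{3/2}n}.
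$$
Off $\mathcal E$ we use $|D|\le\sqrt n$.

**Step 3: concentration.** Let $\mathrm E_i$ denote expectation given $X_1,\dots,X_i$. Since $\varphi_i(0)$ does not depend on $X_i$,
$$
\Psi-\mathrm E\Psi=\sum_i(\mathrm E_i-\mathrm E_{i-1})D_i .
$$
Burkholder's square function inequality holds in $L^k$, $k\ge2$, with constant $k-1$ [4]. The dual Doob inequality states that $\|\sum_i\mathrm E_iV_i\|_{L^r}\le r\|\sum_iV_i\|_{L^r}$ for $V_i\ge0$ and $r\ge1$. With $k=2\log n$, these give
$$
\|\Psi-\mathrm E\Psi\|_{L^k}\le Ck^{3/2}\,\big\||D|\big\|_{L^k}\le C\epsilon_3 .
$$
So $|\Psi-\mathrm E\Psi|\le C\epsilon_3$ with probability at least $1-1/n$.

Unconditionally, $e_i\xi_i$ and $\xi_i$ have the same first three moments. Theorem 3.1 and (3.5) therefore give $|\mathrm E\Psi-\mathrm P(T_n\le y)|\le C\epsilon_3$. On $\mathcal E$, they also give $|\Psi-\mathrm P^*(\lambda(A+S^\circ)\le y)|\le C\epsilon_3$. With (4.1), we conclude that for each fixed $y$,
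$$
\mathrm P\big(|\mathrm P^*(T_n^*\le y)-\mathrm P(T_n\le y)|>C\epsilon\big)\le C/n .\tag{4.2}
$$

**Step 4: quantiles.** Let $y_\pm$ be the quantiles of $T_n$ at levels $1-\alpha\pm K\epsilon$, for a large constant $K$. By (3.16), the atoms of $T_n$ have mass at most $C\epsilon$. So (4.2) implies $y_-<c^B_{1-\alpha}\le y_+$ with probability at least $1-C/n$. This gives both sides of the asserted bound. If one of the levels falls outside $(0,1)$, the corresponding side is trivial. ∎

### 4.3. Proof of Theorem 2.3

Treat the whole matrix as one block. Then $q=\operatorname{Var}(\operatorname{tr}\rho G)$, with $\rho=e^{\beta X}/Z$ held fixed. Put $\tau=cs/\sqrt{\log n}$ with $c$ small, and assume $\epsilon\le c\tau^{17}$. Use the path $Y_u$ with the second family of Section 4.1 and $K$ large. We show that
$$
\mathrm P(A-yI+Y_u\in\mathcal D)\le2n^{-5}\qquad\text{for all }u\text{ and all }y\ge\mathrm ET_n^G+s/2 .\tag{4.3}
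$$

First repeat the expansion (3.18) with $\beta_0^{-1}\log\operatorname{tr}e^{\beta_0X}$ in place of $m$, where $\beta_0=(L/\delta)^{1/3}$. Stop at order two. The second-order terms cancel, and Lemma 3.1(ii) bounds the total remainder by $C\delta\beta_0^2$. For large $K$, it follows that
$$
\mathrm E\lambda(A+Y_u)\le\mathrm ET_n^G+C(\delta L^2)^{1/3}+C\sqrt{t_0L}\le\mathrm ET_n^G+C\tau .
$$

Now define
$$
\Theta=\max\{\operatorname{tr}\rho(A+Y_u):\ \rho\succeq0,\ \operatorname{tr}\rho=1,\ \operatorname{Var}(\operatorname{tr}\rho G)\le\tau^2\}.
$$
If there is no such $\rho$, then $\mathcal D$ is empty. Otherwise $\mathrm E\Theta\le\mathrm ET_n^G+C\tau$.

Write $\zeta_i=a\eta_i\xi_i$. Let $\Theta_i$ be $\Theta$ with $\zeta_i$ resampled, and let $\mathrm E'$ integrate over the new copy. Using a maximizing $\rho$, we get
$$
\sum_i\mathrm E'(\Theta-\Theta_i)_+^2\le V:=2\tau^2+\Big\|\sum_i(\zeta_i^{\otimes2}-\mathrm E\zeta_i^{\otimes2})\Big\| .
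$$
By Jensen's inequality, the same bound holds for $\bar\Theta=\mathrm E_\gamma\Theta$. Theorem 2 of [2] then gives $\|(\bar\Theta-\mathrm E\Theta)_+\|_{L^k}\le C\sqrt k\,\|\sqrt V\|_{L^k}$ for $k\ge2$. For $k=5\log n$, this is at most $C\tau\sqrt{\log n}$, by (3.17) and $\delta\sqrt L\le\tau^2$.

Also, $\Theta$ is $\sqrt2\tau$-Lipschitz in $\gamma$. Markov's inequality and Gaussian concentration thus yield
$$
\Theta\le\mathrm ET_n^G+C\tau\sqrt{\log n}\le\mathrm ET_n^G+s/4
$$
with probability at least $1-2n^{-5}$.

On the event in (4.3), the Gibbs matrix $\rho$ is admissible in the definition of $\Theta$. Its entropy is at most $\log p$, so
$$
\Theta\ge y-L/\beta>\mathrm ET_n^G+s/4 .
$$
This proves (4.3).

Lemma 3.5 now gives (3.19) for $|y-c^G_{1-\alpha}|\le h_0$. Next use the covering that precedes (3.9), keeping $\beta$ fixed. By (3.6) and (4.3),
$$
F(c^G_{1-\alpha}+2h_0)-F(c^G_{1-\alpha}-2h_0)\le CL\big(\tau^{-2}\sqrt L/\beta+n^{-5}\big)\le C\tau^{-2}\epsilon .
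$$
Thus $\mathrm P(T_n\le c^G_{1-\alpha})$ is within $C\tau^{-17}\epsilon$ of both probabilities $\mathrm P(\lambda(A+S_2)\le c^G_{1-\alpha}\pm h_0)$. Let $K\to\infty$. ∎

### 4.4. Proof of Theorem 2.4

Take $\delta=B_n/\sqrt n$ and $\epsilon=\epsilon_2$, and use the families of Section 4.1. Each satisfies $\sum_i\mathrm E\|\xi_i\|^4\le\delta^2$. In the proof of Lemma 3.5, stop all expansions at order three.

Lemma 3.1(i), polarization and (3.6) give
$$
\sup_x|\partial_{H_1}\cdots\partial_{H_4}\Phi_t(x)|\le C\beta^3\sqrt{L/t}\,\prod_k\|H_k\| .
$$
So the fourth-order remainders contribute at most $C\delta^2\beta^3\sqrt L$. By the last assertion of Lemma 3.4, the third-order terms contribute at most $C\delta\beta L$. Since $\beta=\delta^{-1/2}L^{1/4}$, both quantities equal $C\epsilon_2$. We conclude through (3.19), as in Section 4.1. ∎

### 4.5. Proofs of Theorems 2.1 and 2.2 under Condition E

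Let $\hat X_{ij}$ be $X_{ij}1\{\|X_{ij}\|\le8B_n\log n\}$ minus its mean. This truncation preserves symmetry. Put
$$
R_{ij}=\|X_{ij}\|1\{\|X_{ij}\|>8B_n\log n\}.
$$
Condition E gives $\mathrm Ee^{R_{ij}/(2B_n)}\le1+2n^{-4}$ and $\mathrm ER_{ij}^2\le CB_n^2n^{-4}\le Cn^{-3}$. Hence the $\hat X_i$ satisfy Condition B with bound $16\bar B_n$, and Conditions V and M with adjusted constants.

By Chernoff's bound, with probability at least $1-1/n$,
$$
\max_j\sum_i\|X_{ij}-\hat X_{ij}\|\le CB_nL .
$$
All bootstrap weights, or multiplicities, are at most $C\log n$ in absolute value with probability at least $1-1/n$. On these events, truncation changes $T_n$ and $T_n^*$ by at most $C\delta L$.

Couple the two Gaussian matrices through the joint covariance of $(X_i,\hat X_i)$. By (3.1), their difference has norm at most $Cn^{-3/2}\sqrt L$ with probability at least $1-1/n$.

By (3.9) and (3.16) for the truncated matrices, these shifts change probabilities by at most $C(\delta L^{3/2}+\epsilon_3)\le C\epsilon_3$. The Gaussian comparison, (4.2) and the bound on atoms therefore pass to the original matrices. Both theorems follow as before. ∎
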